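\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Set Up}
\newtheorem{notation}[thm]{Notation}
\newtheorem{revision}[thm]{Revision}
\newtheorem{consdef}[thm]{Construction/Definition}
\theoremstyle{remark}
\newtheorem{scholion}[thm]{Scholion}
\numberwithin{equation}{section}

\newcommand{\PP}{{\mathbb P}^1}
\newcommand{\C}{{\mathbb C}}
\newcommand{\dbar}{\overline\partial}
\newcommand{\cN}{{\mathcal N}}

\begin{document}

\title{B\'ezout's theorem for maps of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fatou's count of parabolic points bounds the tangencies between the graph of a
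map and the diagonal by the number of singular values, whatever the degree. We
prove such a bound for every algebraic curve, Theorem \ref{thm:I1}. For a
rational map $f$ it says that an equation $f^n(x)=y$ in a function field has
only $O(n)$ multiple roots, Corollary \ref{cor:I2}. The same estimate gives a
B\'ezout theorem, Theorem \ref{thm:I3}: a compact piece of the graph of any map
of finite type meets a curve of degree $k$ in $O(k^2)$ points. This is best
possible, and needs neither a differential equation nor a growth condition.
Consequently every transcendental function of the Speiser class has
$O((\log H)^2)$ rational points of height at most $H$ on compact pieces of its
graph, Corollary \ref{cor:I4}.
\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

The counts of non-repelling cycles due to Shishikura, \cite{Shi}, and Epstein,
\cite{Eps99}, and their refinement by McQuillan, \cite{McQ}, all charge cycles
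to critical orbits. Their oldest ingredient is Fatou's theorem that each
parabolic basin contains a singular value. Thus if $F$ is a rational map of
degree at least $2$, or a transcendental meromorphic function, with $m$ singular
values, and $\mu_p$ is the multiplicity of a fixed point $p$, then
\begin{equation}\label{I1}
\sum_p (\mu_p-1)\le m .
\end{equation}
The degree of $F$ does not appear. This matters in dynamics, because the
$n^{\rm th}$ iterate of a map of degree $d$ has degree $d^n$ but at most
$(2d-2)n$ critical values. McQuillan hoped that Epstein's method would reach a
weak form of Douady's conjecture on Siegel discs. The full conjecture has since
been proved, for polynomials by Dudko, Luo and Zhang, \cite{DLZ}, and in general
by Geyer, \cite{Gey}, whose proof rests on a quantitative form of this linear
growth.

\smallskip

Now \eqref{I1} is a statement about how the graph of $F$ meets one curve, the
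diagonal. Its proofs iterate $F$, or use that $F_*$ contracts quadratic
differentials, and neither device is available for other curves. We show that
the phenomenon itself has nothing to do with the diagonal: in B\'ezout's
theorem the number of singular values can take the place of the degree.

\smallskip

Following Epstein, \cite{Eps93}, a holomorphic and nowhere locally constant map
$F:W\to\PP$, on an open set $W\subseteq\PP$, is of \emph{finite type} if it is a
covering over the complement of a finite set $S$. The smallest such $S$ is the
set of singular values. Examples are rational maps, meromorphic functions of the
Speiser class, their iterates, horn maps of rational maps, and universal
coverings of punctured spheres.

\begin{thm}[Theorem \ref{thm:count}]\label{thm:I1}
There is an absolute constant $C$ with the following property. Let $F$ be of
finite type with at most $m\ge 3$ singular values. Let $X$ be a compact Riemann
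surface of genus $g$, and $x,y:X\to\PP$ non-constant maps of degrees $l,k$.
Suppose that the solutions $p$ of $F(x(p))=y(p)$ are isolated, and let $\mu_p$
be their multiplicities. Then
\begin{equation}\label{I2}
\sum_p(\mu_p-1)\le C\,(g+km+l).
\end{equation}
\end{thm}

For $x=y={\rm id}$ this is \eqref{I1}, up to the constant. The terms $km$ and $l$
are both attained, Scholion \ref{schol:sharp}. For iterates we get,

\begin{cor}[Corollary \ref{cor:iter}]\label{cor:I2}
Let $f$ be a rational map of degree $d\ge2$, let $X,x,y$ be as above, and
suppose that $n\ge1$ and $f^n(x)\ne y$. Of the $ld^n+k$ solutions of $f^n(x)=y$,
counted with multiplicity, all but $O(g+l+kdn)$ are simple. If $f$ is post
critically finite, the number of exceptions is bounded independently of $n$.
\end{cor}

For comparison, Yamanoi's second main theorem for moving targets, \cite{Yam},
applied to the divisors $f^j(z)=y$, bounds the number of exceptions by $o(d^n)$.
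Bounds independent of $n$ come from differential equations when $f$ is a power
map or a Latt\`es map, cf.\ \cite{UU}.

\smallskip

The estimate behind \eqref{I2} also controls intersections which are not
tangential, provided we stay on a compact piece of the graph. A \emph{curve of
degree $k$} will mean a divisor of bidegree $(k,k)$ in $\PP\times\PP$, e.g.\ that
of a non-zero polynomial $P(x,y)$ of degree at most $k$ in each variable.

\begin{thm}[Theorem \ref{thm:bezout}]\label{thm:I3}
Let $F:W\to\PP$ be of finite type with at most $m$ singular values. Let $Z$ be a
curve of degree $k\ge1$ whose intersections with the graph of $F$ are isolated,
and count them with multiplicity.
\begin{enumerate}
\item Over a compact set $K\subset W$ there are at most $C(F,K)\,k^2$
intersections.
\item If a disc $\{|y-y_0|<2r\}$ contains no singular value, then on any one
branch of $F^{-1}$ there are at most $C\,k(m+k)$ intersections with
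$|y-y_0|\le r$, where $C$ is absolute.
\end{enumerate}
\end{thm}

Both bounds are optimal up to the constant. For $F=\exp$ item (1) is due to
Tijdeman, \cite{Tij}. For general holomorphic functions the number of
intersections can grow arbitrarily fast with $k$. The polynomial bounds that we
know of assume a differential equation, \cite{Bin}, or conditions on the growth
or the Taylor coefficients, or hold only along a sequence of degrees, \cite{CP},
\cite{CY}. Functions of the Speiser class can grow arbitrarily fast, \cite{Bis}.
They also include the Poincar\'e functions of post critically finite maps, which,
apart from those built from exponential and elliptic functions, satisfy no
algebraic differential equation, \cite{Ritt}.

\smallskip

Zero estimates are what is needed to improve the bound $O(H^\varepsilon)$ of
Bombieri and Pila, \cite{BP}, on the rational points of a transcendental graph to
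a power of $\log H$, as in Wilkie's conjecture, cf.\ \cite{BN}. This has been done
for various special functions and under growth conditions, e.g.\ \cite{Mas},
\cite{BJ}, \cite{BJS}. Here we obtain,

\begin{cor}[Corollary \ref{cor:points}]\label{cor:I4}
Let $F$ be of finite type on a connected open set $W$, and not an algebraic
function, and let $K\subset W$ be compact. For $D\ge1$ and $H\ge e$, the number of
$\alpha\in K$ such that $\alpha$ and $F(\alpha)$ have height at most $H$ and generate
a number field of degree at most $D$ is at most
\begin{equation}\label{I3}
C(F,K)\,D^4(\log H)^2 .
\end{equation}
\end{cor}

The proofs compare two pull backs to $X$ of the hyperbolic metric of
$\PP\setminus S$, one by $y$ and one by $G=F\circ x$. The first has area $O(km)$,
and the second is infinite on the boundary of its domain. So Gauss--Bonnet bounds
the energy of their ratio on the set where they are comparable, \S\ref{S:GB}. This
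is the only use of finite type, and it replaces the contraction of $F_*$. In
\S\ref{S:defect} we measure the distance between the $1$-jets of $G$ and $y$ by a
map $J$ to $\C^2$ which is holomorphic up to a bounded error. Stokes' theorem then
bounds the Laplacian of $\log|J|$, and Theorem \ref{thm:I1} follows in
\S\ref{S:count}. To pass from $J$ to $G-y$ we need a lemma on the logarithmic
derivative, \S\ref{S:log}, after which Theorem \ref{thm:I3} is the
Poincar\'e--Lelong formula, \S\ref{S:bezout}.

\smallskip

The closest earlier work is the energy estimate of \cite[\S1.2, \S4]{Gey}. There a
\emph{defect} measures how far an inverse branch is from the identity, and the
energy of truncations of its logarithm is bounded in terms of the number of
singular values, independently of the number of branches. Our Fact \ref{fact:main}
is an estimate of that kind with the diagonal replaced by any curve, and we have
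kept Geyer's word. Counting singular zeros by the Laplacian of the logarithm of a
$1$-jet is a device of Dong, \cite{Dong}, and the use of level bands in
\S\ref{S:log} is that of \cite{BBG}. We do not obtain an exact inequality such as
\eqref{I1}, and we have not computed $C$.

\tableofcontents

\section{Gauss--Bonnet}\label{S:GB}

We work throughout in the following,

\begin{setup}\label{setup}
Let $F:W\to\PP$ be of finite type, and $S$ a set of $m\ge3$ points containing its
singular values. Put $\Sigma=\PP\setminus S$, with its complete metric $\rho$ of
curvature $-1$, and $W^\circ=F^{-1}(\Sigma)$. Let $X$ be a compact Riemann surface of
genus $g$, with non-constant maps $x,y:X\to\PP$ of degrees $l,k$, and put
\begin{equation}\label{G1}
G=F\circ x:x^{-1}(W)\longrightarrow\PP,\qquad N=g+km+l .
\end{equation}
Let $E\subset X$ be the finite set consisting of $y^{-1}(S)$ and the critical points
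of $x$ and $y$. Write $X^*=X\setminus E$ and $W^*=X^*\cap G^{-1}(\Sigma)$. We have a
metric on $X^*$ and a function on $W^*$,
\begin{equation}\label{G2}
\lambda=y^*\rho,\qquad v=\log\frac{G^*\rho}{\lambda},
\end{equation}
and since both pull backs have curvature $-1$,
\begin{equation}\label{G3}
\int_{X^*}\lambda^2=2\pi k(m-2),\qquad \Delta v=(e^{2v}-1)\lambda^2 .
\end{equation}
Gradients and densities are taken in any local coordinate, and the integrals in
which they occur are conformally invariant. The constants in $\lesssim$ and
$O(\ )$ are absolute unless we say otherwise.
\end{setup}

We will also make repeated use of the following,

\begin{notation}\label{not:cap}
Given finitely many points of $X$, with disjoint coordinate discs $|z|\le r_0$
about them, and $0<r<r_0$, let $\xi_r$ be $1$ where $|z|\le r$, zero off the discs,
and affine in $\log|z|$ in between. Then $\|\nabla\xi_r\|_2\to0$ as $r\to0$. If $h$
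is Lipschitz on the annuli, and $M_s h$ is its mean on $|z|=s$, then
\begin{equation}\label{G4}
\int\nabla\xi_r\cdot\nabla h=\frac{2\pi}{\log(r_0/r)}\sum\,(M_rh-M_{r_0}h),
\end{equation}
the sum being over the given points.
\end{notation}

The hypothesis of finite type enters by way of,

\begin{fact}\label{fact:GB}
In Set Up \ref{setup},
\begin{enumerate}
\item $v\to+\infty$ at every point of $X^*$ on the boundary of $W^*$;
\item $\int_{|v|<1}|\nabla v|^2\lesssim N$.
\end{enumerate}
\end{fact}

\begin{proof}
As $W^\circ\to\Sigma$ is a covering, $F^*\rho$ is the hyperbolic metric of each
component of $W^\circ$. In particular $W^\circ$ omits at least three points. By the
Schwarz lemma $F^*\rho$ dominates the hyperbolic metric of the complement of any
three omitted points. Hence it is bounded below by a multiple of the spherical
metric, and its ratio to that metric tends to infinity at each point of
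$\partial W^\circ$. Since $x$ is unramified on $X^*$, this gives (1).

Let $z$ be a coordinate at $p\in E$, and $e_p$ the local degree of $x$ at $p$. Then
$G^*\rho\ge c|z|^{e_p-1}$ for some $c>0$. The density $\lambda$ is bounded near $p$ if
$y(p)\notin S$, and $|z|\lambda$ is bounded if $y(p)\in S$. So there are constants
$C_p$ such that, on $W^*$ near $p$,
\begin{equation}\label{G5}
v\ge n_p\log|z|-C_p,\qquad\text{where}\quad \sum_{p\in E}n_p\le (2g-2+2l)+km .
\end{equation}
Put $T(s)=\min\{(1-s)^+,2\}$, and let $\Theta$ be the primitive of $T$ which vanishes
for $s\ge1$. Thus $2\min\{s-1,0\}\le\Theta(s)\le0$. By (1), the functions $T(v)$ and
$\Theta(v)$, extended by zero, are locally Lipschitz on $X^*$. For $\xi_r$ associated
to $E$, the function $(1-\xi_r)T(v)$ has compact support in $W^*$. Testing
\eqref{G3} against it gives
\begin{equation}\label{G6}
\int_{|v|<1}(1-\xi_r)|\nabla v|^2=\int(1-\xi_r)T(v)\Delta v-\int\nabla\xi_r\cdot\nabla\Theta(v).
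\end{equation}
The first term on the right is at most $2e^2\int\lambda^2$. By \eqref{G4} and
\eqref{G5} the second, with its sign, is at most $4\pi\sum n_p+o(1)$ as $r\to0$.
This proves (2).
\end{proof}

\section{The Defect}\label{S:defect}

We must compare tangent vectors at nearby points of $\Sigma$, uniformly however
the points of $S$ cluster. To this end recall,

\begin{revision}\label{rev:patch}
There is an absolute $\varepsilon_0\in(0,1)$ such that $\Sigma$ carries a locally
finite Lipschitz partition of unity $(\psi_j)$, and for each $j$ a nowhere vanishing
holomorphic $1$-form $\omega_j$ on the $\varepsilon_0$-neighbourhood of the support
of $\psi_j$, with
\begin{equation}\label{D1}
\sum_j|\nabla\psi_j|\lesssim\rho,\qquad |\nabla b_j|\le\rho,\quad\text{where}\quad
b_j=\log\frac{|\omega_j|}{\rho}.
\end{equation}
Near a point of $S$ only one $\psi_j$ is non-zero, and there $\omega_j$ is a multiple
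of $d\zeta/\zeta$ for a local coordinate $\zeta$ on $\PP$.
\end{revision}

\begin{proof}
Let $\iota$ be the injectivity radius, a $1$-Lipschitz function. By the collar
lemma, \cite[Ch.~4]{Bus}, for a small absolute $\varepsilon_0$ each component of
$\{\iota<20\varepsilon_0\}$ is the quotient of a region of the upper half plane by
$\tau\mapsto\tau+1$ or by a dilation. It carries the form $d\tau$, resp.\ $d\tau/\tau$,
for which $b_j$ is $\log{\rm Im}\,\tau$, resp.\ $\log\sin\arg\tau$. On each such
component take a bump function of $\iota$ which is $1$ for $\iota\le5\varepsilon_0$
and $0$ for $\iota\ge10\varepsilon_0$.

Next choose a maximal $\varepsilon_0$-separated subset of $\{\iota\ge5\varepsilon_0\}$.
About each of its points take a bump function equal to $1$ on the ball of radius
$\varepsilon_0$ and supported in the ball of radius $2\varepsilon_0$. The ball of
radius $4\varepsilon_0$ lifts to the upper half plane, and we take the form $d\tau$.
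The supports have bounded overlap, so we may divide the bump functions by their
sum.
\end{proof}

This allows us to make our main,

\begin{consdef}\label{def:defect}
On $W^*$ let $\delta$ be the $\rho$-distance between $G$ and $y$, and put
\begin{equation}\label{D2}
\cN=\{\delta<\varepsilon_0,\ |v|<1\}\subseteq W^*.
\end{equation}
Where $\delta<\varepsilon_0$ and $y$ is in the support of $\psi_j$, the function
$R_j=G^*\omega_j/y^*\omega_j$ is defined, and it is holomorphic. The \emph{defect} is
the locally Lipschitz map
\begin{equation}\label{D3}
J=(w,\delta):\cN\longrightarrow\C^2,\qquad w=\sum_j(\psi_j\circ y)\,R_j-1 .
\end{equation}
\end{consdef}

To estimate it, choose at a point with $\delta<\varepsilon_0$ a shortest geodesic from
$G$ to $y$, and let $\Pi$ be parallel transport along it. Define a complex number
$R$ by $\Pi\circ dG=R\,dy$, so that $|R|=e^v$. In the frame dual to $\omega_j$ the
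Levi-Civita connection has the form $-2\partial b_j$. Hence, by \eqref{D1},
\begin{equation}\label{D4}
R_j=(1+O(\delta))R,\qquad\text{and on $\cN$,}\quad w=R-1+O(\delta).
\end{equation}

\begin{fact}\label{fact:J}
Almost everywhere on $\cN$,
\begin{equation}\label{D5}
|\dbar J|\lesssim|J|\,\lambda,\qquad |\nabla J|\lesssim|\nabla v|+\lambda .
\end{equation}
In particular $\int_{\cN}|\nabla J|^2\lesssim N$. Further, there is an absolute
$\varepsilon\in(0,1/4)$ such that $\{|J|\le2\varepsilon\}$ is closed in $X^*$.
\end{fact}

\begin{proof}
The first variation of length gives $|\nabla\delta|\le|R-1|\lambda$. By \eqref{D4}
this is $\lesssim|J|\lambda$, and $J$ is bounded. As the $R_j$ are holomorphic and
$\sum\psi_j=1$,
\begin{equation}\label{D6}
\dbar w=\sum_j(R_j-R)\,\dbar(\psi_j\circ y)=O(\delta\lambda),
\end{equation}
whence the first inequality. Next $\log|R_j|=v+b_j\circ G-b_j\circ y$, and $R_j$ is
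bounded and holomorphic, so
$|\nabla R_j|\lesssim|\nabla\log|R_j||\lesssim|\nabla v|+\lambda$. This gives the second
inequality, and the integral is then bounded by Fact \ref{fact:GB} and \eqref{G3}.

Finally, for small $\varepsilon$, \eqref{D4} shows that $|J|\le2\varepsilon$ implies
$\delta\le\varepsilon_0/2$ and $|v|\le1/2$. A limit in $X^*$ of such points lies in
$W^*$ by Fact \ref{fact:GB}\,(1), and so in $\cN$.
\end{proof}

Fix a smooth function $\kappa:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\varepsilon]$ and
to $0$ on $[2\varepsilon,\infty)$. For $0\le\theta\le\varepsilon$ and $Z\in\C^2$ put
\begin{equation}\label{D7}
\Phi_\theta(Z)=\kappa(|Z|)\log(|Z|^2+\theta^2),\qquad U_\theta=\Phi_\theta\circ J,\qquad U=U_0 ,
\end{equation}
where $U_\theta$ is extended by zero off $\cN$. Thus $U\le U_\theta\le0$, and
$U_\theta\to U$ as $\theta\to0$. For $\theta>0$, Fact \ref{fact:J} shows that $U_\theta$
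is locally Lipschitz on $X^*$, bounded, and of finite energy, so it belongs to
$W^{1,2}(X)$. Everything that follows is deduced from,

\begin{fact}\label{fact:main}
For $0<\theta\le\varepsilon$, and every Lipschitz function $\xi$ on $X$,
\begin{align}
\int_{|J|\le\theta}|\nabla J|^2&\lesssim N\theta^2,\label{D8}\\
\Bigl|\int_X\nabla\xi\cdot\nabla U_\theta\Bigr|&\lesssim N\|\xi\|_\infty+N^{1/2}\|\nabla\xi\|_2 .\label{D9}
\end{align}
\end{fact}

\begin{proof}
Normalise $d^c=i(\dbar-\partial)$, so that on a Riemann surface $dd^c$ is the
Laplacian. Let $\beta=J^*(d^c\Phi_\theta)$, extended by zero to $X^*$. As $J$ is
locally Lipschitz and $\{|J|\le2\varepsilon\}$ is closed in $X^*$, we have
$d\beta=J^*(dd^c\Phi_\theta)$ on $X^*$ in the sense of distributions. By Fact
\ref{fact:J}, $\beta\in L^2$ and $d\beta\in L^1$. Multiplying $\xi$ by $1-\xi_r$, with
$\xi_r$ associated to $E$, and letting $r\to0$, we get
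\begin{equation}\label{D10}
\int_X\xi\,d\beta=-\int_Xd\xi\wedge\beta .
\end{equation}
In particular $\int d\beta=0$.

If $L$ is the Levi form of $\Phi_\theta$ at $J$, the density of $d\beta$ in a
coordinate $z$ is
\begin{equation}\label{D11}
4\,L(\partial J/\partial z)-4\,L(\partial J/\partial\overline z).
\end{equation}
Where $|J|\le\varepsilon$ the eigenvalues of $L$ are $\theta^2/(|J|^2+\theta^2)^2$ and
$1/(|J|^2+\theta^2)$. So by \eqref{D5} there are absolute $c,C>0$ for which
\begin{equation}\label{D12}
d\beta\ge c\,\frac{\theta^2|\nabla J|^2}{(|J|^2+\theta^2)^2}-C\lambda^2
\qquad\text{on }\{|J|\le\varepsilon\}.
\end{equation}
Where $|J|\ge\varepsilon$ the derivatives of $\Phi_\theta$ are bounded independently of
$\theta$, and $|d\beta|\lesssim|\nabla J|^2$. Hence the negative part of $d\beta$ has
integral $\lesssim N$. As the total integral is zero,
\begin{equation}\label{D13}
\int_X|d\beta|\lesssim N ,
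\end{equation}
and \eqref{D8} follows from \eqref{D12}.

The forms $\beta$ and $d^cU_\theta$ would be equal if $J$ were holomorphic. In general
their difference is $\lesssim|\nabla\Phi_\theta(J)|\,|\dbar J|$, which is
$\lesssim\lambda$ because $|\nabla\Phi_\theta(Z)|\lesssim1/|Z|$. So \eqref{D9} follows
from \eqref{D10}, \eqref{D13} and the Cauchy--Schwarz inequality.
\end{proof}

\section{The Count}\label{S:count}

If $G(p)=y(p)$, the multiplicity $\mu_p$ is the order at $p$ of
$\zeta\circ G-\zeta\circ y$, for any local coordinate $\zeta$ at $y(p)$.

\begin{thm}\label{thm:count}
In Set Up \ref{setup} suppose that every $\mu_p$ is finite. Then
$\sum_p(\mu_p-1)\lesssim N$.
\end{thm}

\begin{proof}
Let $a_p$ be the local degree of $y$ at $p$. By Riemann--Hurwitz
$\sum(a_p-1)\lesssim N$. It is therefore enough to bound $\sum\nu_p$, where
$\nu_p=\mu_p-a_p$, over any finite set of solutions with $\nu_p>0$.

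Let $z$ be a coordinate at one of them. Choose $\zeta$, vanishing at $y(p)$, so that
one of the forms $\omega_j$ is $d\zeta$ if $y(p)\in\Sigma$, or a multiple of
$d\zeta/\zeta$ if $y(p)\in S$. Then $\zeta\circ G=(1+O(z^{\nu_p}))\,\zeta\circ y$, with a
constant depending on $p$. In either case it follows that $\delta$ and $R_j-1$ are
$O(|z|^{\nu_p})$. By \eqref{D4} a punctured disc $0<|z|\le r_0$ lies in $\cN$, with
$0<|J|\le C_p|z|^{\nu_p}$. So $U$ is continuous on it, and
\begin{equation}\label{C1}
M_rU\le2\nu_p\log r+C'_p .
\end{equation}
Apply \eqref{D9} to the function $\xi_r$ associated to our finite set, use
\eqref{G4}, and let $\theta\to0$. This gives
\begin{equation}\label{C2}
\frac{2\pi}{\log(r_0/r)}\sum_p(M_{r_0}U-M_rU)\lesssim N+N^{1/2}\|\nabla\xi_r\|_2 .
\end{equation}
Letting $r\to0$ we conclude from \eqref{C1} that $4\pi\sum\nu_p\lesssim N$.
\end{proof}

\begin{cor}\label{cor:iter}
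Let $f$ be a rational map of degree $d\ge2$, and suppose that $n\ge1$ and
$f^n\circ x\ne y$. The multiple solutions of $f^n\circ x=y$, counted with
multiplicity, number $\lesssim g+l+kdn$. If the post critical set of $f$ has
cardinality $m_0<\infty$, they number $\lesssim g+l+km_0$.
\end{cor}

\begin{proof}
The critical values of $f^n$ are the first $n$ images of the critical points of
$f$. Moreover $\mu_p\le2(\mu_p-1)$ at a multiple solution.
\end{proof}

As to the size of the bound,

\begin{scholion}\label{schol:sharp}
For $m\ge3$ the polynomial $F(z)=z+z^m$ has $m$ critical values on $\PP$. With
$X=\PP$ and $x=y=z^k$, the solution $z=0$ has multiplicity $km$. With $F={\rm id}$,
$x=z+z^l$ and $y=z$, it has multiplicity $l$.

Similarly $0$ is not a critical value of $z+z^m$, and $(x-y)^k$ vanishes to order
$km$ at the origin of its graph. For any $F$ which is not algebraic, linear
algebra gives a curve of degree $k$ through $(k+1)^2-1$ prescribed points of the
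graph. So neither bound in Theorem \ref{thm:I3} can be improved, except in the
constant.
\end{scholion}

\section{Logarithmic derivatives}\label{S:log}

The function $U$ sees only the points where $G-y$ and its derivative are both
small. We now show that on average it makes little difference to forget the
derivative. For a closed square $Q\subset\C$ of side at most $1$, put
$X_Q=x^{-1}(Q)$. Let $dA$ be the pull back by $x$ of Lebesgue measure, and let a
prime denote $d/dx$.

\begin{lem}\label{lem:log}
Let $\varphi$ be meromorphic near $X_Q$, and nowhere locally zero. Put
$V=(\varphi,\varphi')$, and suppose that for some $M\ge2$,
\begin{equation}\label{L1}
\int_{X_Q\cap\{|V|\le\theta\}}|V'|^2\,dA\le M\theta^2\qquad\text{for all }\theta>0 .
\end{equation}
Then
\begin{equation}\label{L2}
\int_{X_Q}\log\frac{|V|}{|\varphi|}\,dA\lesssim l\log M .
\end{equation}
\end{lem}

\begin{proof}
We first show that
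\begin{equation}\label{L3}
\int_{X_Q}\frac{|V'|}{|V|}\,dA\lesssim l\,M^{3/2}.
\end{equation}
Fix $1\le i\le l$. For a point of $Q$, let $h$ be the $i^{\rm th}$ smallest value of
$\log|V|$ on the fibre of $x$ over it, and $\Gamma$ the value of $|V'|/|V|$ at the
corresponding point of the fibre. Off a finite set $h$ is locally Lipschitz, and
$|\nabla h|\le\Gamma$ almost everywhere.

Let $h_0$ be a median of $h$ on $Q$. For $n\ge0$ let $A_n$ be the area of
$\{h\ge h_0+n\}$, and $B_n$ the band $\{h_0+n\le h<h_0+n+1\}$. By \eqref{L1},
$\int_{B_n}\Gamma^2\lesssim M$, so
\begin{equation}\label{L4}
\int_{B_n}\Gamma\lesssim M^{1/2}(A_n-A_{n+1})^{1/2}.
\end{equation}
The function $h_n=\min\{(h-h_0-n)^+,1\}$ belongs to $W^{1,2}(Q)$ and vanishes on at
least half of $Q$. So the Sobolev inequality $\|h_n\|_2\lesssim\|\nabla h_n\|_1$ and
\eqref{L4} give $A_{n+1}\lesssim M(A_n-A_{n+1})$. Hence $A_n\le(1-c/M)^n$ for an
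absolute $c>0$, and the sum of \eqref{L4} over $n$ is $\lesssim M^{3/2}$. The same
argument applies below the median, and summing over $i$ proves \eqref{L3}.

Over almost every horizontal segment of $Q$ the $l$ branches of $V$ are smooth,
finite and non-zero. Take one branch, and cut the segment into at most
$1+100\int|V'|/|V|$ intervals on each of which $\int|V'|/|V|\le1/100$. On such an
interval $V$ differs from its value $V_0$ at any given point by at most $|V_0|/50$.
Suppose that $t\le1/10$, and that $|\varphi|<t|V|$ at the given point. Then $\varphi'$
has modulus at least $0.99|V_0|$ there, and it varies by at most $|V_0|/50$. So the
part of the interval where $|\varphi|<t|V|$ has length at most $6t$. By Fubini and
\eqref{L3}, the area of $X_Q\cap\{|\varphi|<t|V|\}$ is therefore
\begin{equation}\label{L5}
\lesssim l\min\{1,\,tM^{3/2}\},\qquad 0<t\le1 .
\end{equation}
Integrating against $dt/t$ gives \eqref{L2}.
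\end{proof}

To apply this we need the following,

\begin{defn}\label{def:good}
For $B\ge1$, the square $Q$ is \emph{$B$-good} if $F$ is holomorphic near $Q$, the
functions $|F|$, $|F'|$, $1/|F'|$, $|F''|$ are at most $B$ on $Q$, and the Euclidean
$1/B$-neighbourhood of $F(Q)$ lies in $\Sigma$, with the density of $\rho$ there between
$1/B$ and $B$.
\end{defn}

Let $\sigma$ be the chordal distance between $G$ and $y$, i.e.
\begin{equation}\label{L6}
\sigma^2=\frac{|G-y|^2}{(1+|G|^2)(1+|y|^2)} .
\end{equation}

\begin{fact}\label{fact:compare}
If $Q$ is $B$-good, and $G-y$ is nowhere locally zero near $X_Q$, then
\begin{equation}\label{L7}
\int_{X_Q}|U-\log\sigma^2|\,dA\lesssim l\log N ,
\end{equation}
with a constant depending only on $B$.
\end{fact}

\begin{proof}
In this proof all constants may depend on $B$, and we ignore the finite set $E$.
Put $\varphi=G-y$ and $V=(\varphi,\varphi')$. If either of $\delta$, $|\varphi|$ is small,
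then they are comparable. At such a point write $\omega_j=e_j(\zeta)\,d\zeta$ in the
affine coordinate $\zeta$ of the target, for each $j$ with $y$ in the support of
$\psi_j$. On a Euclidean disc of definite radius about $y$, the function $|e_j|$ is
comparable to its value at the centre, by \eqref{D1}. So by Cauchy's estimates the
first two derivatives of $\log e_j$ are bounded on a smaller disc. Now
\begin{equation}\label{L8}
R_j=\frac{F'}{y'}\cdot\frac{e_j(G)}{e_j(y)},\qquad y'=F'-\varphi',\qquad
\Bigl(\frac{F'}{y'}\Bigr)'=\frac{F'\varphi''-F''\varphi'}{(y')^2},
\end{equation}
where $F',F''$ are evaluated at $x$. By \eqref{D4} and \eqref{L8}, if $|V|$ is small
the point belongs to $\cN$ and $|J|$ is small, and conversely. At such points
$e_j(G)/e_j(y)=1+O(|\varphi|)$, the derivative of this quotient is $O(|V|)$, and
\begin{equation}\label{L9}
w=\frac{\varphi'}{y'}+O(|\varphi|),\qquad
\frac{\partial w}{\partial x}=(1+O(|V|))\frac{\varphi''}{F'}+O(|V|).
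\end{equation}
Thus $|J|$ and $|V|$ are comparable when either is small, and then
$|V'|\lesssim|\nabla J|+|V|$, the gradient being taken in the coordinate $x$. By
\eqref{D8} this proves \eqref{L1}, with $M\lesssim N$, for $\theta$ less than some
$c>0$.

For $\theta\ge c$ write $V=(F,F')-(y,y')$. Where $|V|\le\theta$ we have
$|y|+|y'|\lesssim\theta$. The meromorphic functions $y$ and $y'=dy/dx$ on $X$ are
constant or have degree at most $k$ and $2g+2l+2k$ respectively. So by the area
formula the integral of $|y'|^2+|y''|^2$ over this set is $\lesssim N\theta^2$. Hence
\eqref{L1} holds for all $\theta$, with $M\lesssim N$.

Finally, on $X_Q$,
\begin{equation}\label{L10}
U=2\log\min\{|V|,1\}+O(1),\qquad \log\sigma^2=2\log\min\{|\varphi|,1\}+O(1).
\end{equation}
So $|U-\log\sigma^2|\le2\log(|V|/|\varphi|)+O(1)$, and Lemma \ref{lem:log} applies.
\end{proof}

\section{The B\'ezout Theorem}\label{S:bezout}

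\begin{thm}\label{thm:bezout}
Let $F:W\to\PP$ be of finite type with at most $m$ singular values, and $Z$ a curve
of degree $k\ge1$. Count intersections with multiplicity, and suppose that they
are isolated.
\begin{enumerate}
\item For compact $K\subset W$, the curve $Z$ meets the graph of $F$ over $K$ in at
most $C(F,K)\,k^2$ points.
\item If $\{|y-y_0|<2r\}$ contains no singular value, and $\phi$ is a branch of
$F^{-1}$ on it, then $Z$ meets $\{(\phi(y),y):|y-y_0|\le r\}$ in $\lesssim k(m+k)$
points.
\end{enumerate}
\end{thm}

\begin{proof}
Both statements are invariant under M\"obius transformations of either factor. In
each case we will choose $S$, and a smooth function $\xi:\C\to[0,1]$ with compact
support in $W$, such that
\begin{itemize}
\item[(a)] $\xi=1$ near the projection of the piece of the graph under
consideration;
\item[(b)] the support of $\nabla\xi$ is covered by at most $B$ squares which are
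$B$-good;
\item[(c)] $|\Delta\xi|$, $\|\nabla\xi\|_2$ and $\int\xi\,F^*\omega$ are at most $B$,
where $\omega=dd^c\log(1+|y|^2)$.
\end{itemize}

For (1) take any $S$ as in Set Up \ref{setup}. By compactness we may replace $K$ by a
small neighbourhood of one point. Choose coordinates in which this point is $0$
and $F(0)$ is finite. There is a disc about $0$ on which $F$ is holomorphic, and
which meets $F^{-1}(S)$ at most in $0$. Take $\xi$ supported in this disc and equal
to $1$ near $0$. Then (a)--(c) hold with $B$ independent of $Z$.

For (2) normalise so that $y_0=0$ and $r=1$. As $\phi$ is univalent, we may also
suppose that it omits $\infty$, and that $\phi(0)=0$, $\phi'(0)=1$. Let $S$ consist of
the singular values together with $\pm2$ and $\infty$. By the Schwarz lemma the
density of $\rho$ on $|y|\le1.9$ lies between those of the hyperbolic metrics of
$\C\setminus\{\pm2\}$ and of $\{|y|<2\}$. Define $\xi$ by $\xi\circ\phi=\xi_0$, where
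$\xi_0$ is a fixed bump function supported in $|y|<1.5$ and equal to $1$ near
$|y|\le1$. By Koebe's theorems (a)--(c) hold with $B$ absolute.

Smooth curves are dense among those of degree $k$. By Rouch\'e's theorem, a
sufficiently small perturbation of $Z$ has at least as many intersections over
$\{\xi=1\}$ as we wish to count, and its intersections near the support of $\xi$
and the squares of (b) remain isolated. So we may suppose that $Z=X$ is smooth. It
is then connected of genus $(k-1)^2$, its projections $x,y$ have degree $k$, and
the intersection multiplicities are the $\mu_p$. We are in Set Up \ref{setup}, with
\begin{equation}\label{B1}
l=k,\qquad N\lesssim k(m+k).
\end{equation}
Put $\widetilde\xi=\xi\circ x$. The Poincar\'e--Lelong formula for \eqref{L6} gives
\begin{equation}\label{B2}
4\pi\sum_p\mu_p\,\widetilde\xi(p)=\int_X\log\sigma^2\;dd^c\widetilde\xi
+\int_X\widetilde\xi\,(G^*\omega+y^*\omega).
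\end{equation}
From now on constants may depend on $B$. The last integral is $\lesssim k$. By Fact
\ref{fact:compare}, $U$ is integrable over the support of $dd^c\widetilde\xi$, and
replacing $\log\sigma^2$ by $U$ changes the first integral by $\lesssim k\log N$.
Finally $\|\nabla\widetilde\xi\|_2^2=k\|\nabla\xi\|_2^2$, so by dominated convergence and
\eqref{D9},
\begin{equation}\label{B3}
\Bigl|\int_XU\,dd^c\widetilde\xi\Bigr|
=\lim_{\theta\to0}\Bigl|\int_X\nabla\widetilde\xi\cdot\nabla U_\theta\Bigr|\lesssim N .
\end{equation}
Altogether \eqref{B2} is $\lesssim N+k\log N\lesssim k(m+k)$.
\end{proof}

In particular, for a rational map of degree $d$, each inverse branch of $f^n$ as in
item (2) meets a curve of degree $k$, which does not contain it, in
$O(k(dn+k))$ points.

\section{Algebraic points}\label{S:points}

Height means absolute multiplicative Weil height. We use Liouville's inequality,
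\cite[Proposition 3.14]{Wal}, in the following form. Let $\alpha_1,\alpha_2$ have
height at most $H$ and generate a field of degree at most $D$. Let
$P\in{\mathbb Z}[x,y]$ have degree at most $k$ in each variable, and let $L(P)$ be the
sum of the moduli of its coefficients. Then
\begin{equation}\label{P1}
P(\alpha_1,\alpha_2)=0\qquad\text{or}\qquad|P(\alpha_1,\alpha_2)|\ge\bigl(L(P)H^{2k}\bigr)^{-D}.
\end{equation}
The construction of the auxiliary polynomial below is standard, cf.\ \cite{BP},
\cite{Mas}.

\begin{cor}\label{cor:points}
Let $F$ be of finite type on a connected open set $W$, and not an algebraic
function, and let $K\subset W$ be compact. For $D\ge1$ and $H\ge e$ there are at most
$C(F,K)D^4(\log H)^2$ points $\alpha\in K$ such that $\alpha,F(\alpha)$ are algebraic of
height at most $H$, and $[{\mathbb Q}(\alpha,F(\alpha)):{\mathbb Q}]\le D$.
\end{cor}

\begin{proof}
Inversion preserves heights. So by compactness we may suppose that
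$K=\{|x-x_0|\le r/4\}$, and that $F$ is holomorphic near $\{|x-x_0|\le r\}$. Put
$h=\log H$. There are more than $e^{k^3h}$ polynomials $P$ of degree at most $k$ in
each variable with integer coefficients in $[0,e^{kh}]$. For each of them the
function
\begin{equation}\label{P2}
z\longmapsto P\bigl(x_0+rz,\,F(x_0+rz)\bigr)
\end{equation}
is bounded on the unit disc by $e^{C_1kh}$, where $C_1$ depends only on $F$ and the
disc. So are its Taylor coefficients. Put
\begin{equation}\label{P3}
T=\lceil C_2Dkh\rceil,\qquad C_2=\max\{4C_1,10\},\qquad k=\lceil C_3D^2h\rceil,
\end{equation}
with $C_3$ so large, in terms of $C_2$, that $k^3h>4T^2$. The possible values of the
first $T$ Taylor coefficients are covered by at most $e^{4T^2}$ products of squares
of side $e^{-T}$. Two of our polynomials therefore fall in the same product.

Their difference $P\ne0$ has $L(P)\le e^{3kh}$. For this $P$ the first $T$
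coefficients of \eqref{P2} have modulus at most $2e^{-T}$, and the others at most
$2e^{T/4}$. Hence on $K$,
\begin{equation}\label{P4}
|P(x,F(x))|\le6e^{-T}<e^{-5Dkh}.
\end{equation}
By \eqref{P1}, $P(x,F(x))$ vanishes at every point that we are counting. It is not
identically zero, since $F$ is not algebraic. So by Theorem \ref{thm:bezout}\,(1)
there are at most $C(F,K)k^2$ such points.
\end{proof}

\begin{thebibliography}{Eps99}

\bibitem[BBG]{BBG}
Ph.~B\'enilan, L.~Boccardo, T.~Gallou\"et, R.~Gariepy, M.~Pierre and J.~L.~V\'azquez,
\emph{An $L^1$-theory of existence and uniqueness of solutions of nonlinear
elliptic equations}, Ann. Scuola Norm. Sup. Pisa (4) \textbf{22} (1995), 241--273.

\bibitem[Bin]{Bin}
G.~Binyamini, \emph{Zero counting and invariant sets of differential equations},
Int. Math. Res. Not. (2019).

\bibitem[BN]{BN}
G.~Binyamini and D.~Novikov, \emph{Wilkie's conjecture for restricted elementary
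functions}, Ann. of Math. \textbf{186} (2017), 237--275.

\bibitem[Bis]{Bis}
C.~J.~Bishop, \emph{Constructing entire functions by quasiconformal folding},
Acta Math. \textbf{214} (2015), 1--60.

\bibitem[BP]{BP}
E.~Bombieri and J.~Pila, \emph{The number of integral points on arcs and ovals},
Duke Math. J. \textbf{59} (1989), 337--357.

\bibitem[BJ]{BJ}
G.~Boxall and G.~Jones, \emph{Rational values of entire functions of finite
order}, Int. Math. Res. Not. (2015).

\bibitem[BJS]{BJS}
G.~Boxall, G.~Jones and H.~Schmidt, \emph{Rational values of transcendental
functions and arithmetic dynamics}, arXiv:1808.07676.

\bibitem[Bus]{Bus}
P.~Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Progress in
Mathematics 106, Birkh\"auser, 1992.

\bibitem[CP]{CP}
D.~Coman and E.~A.~Poletsky, \emph{Transcendence measures and algebraic growth of
entire functions}, Invent. Math. \textbf{170} (2007), 103--145.

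\bibitem[CY]{CY}
G.~Comte and Y.~Yomdin, \emph{Zeroes and rational points of analytic functions},
arXiv:1608.02455.

\bibitem[Don]{Dong}
R.-T.~Dong, \emph{Nodal sets of eigenfunctions on Riemann surfaces},
J. Differential Geom. \textbf{36} (1992), 493--506.

\bibitem[DLZ]{DLZ}
D.~Dudko, Y.~Luo and R.~Zhang, \emph{Multicritical pseudo-Siegel bounds and the
optimality of the Brjuno condition for all neutral polynomials},
arXiv:2610.37468.

\bibitem[Eps93]{Eps93}
A.~Epstein, \emph{Towers of finite type complex analytic maps}, Ph.D. thesis, City
University of New York, 1993.

\bibitem[Eps99]{Eps99}
A.~Epstein, \emph{Infinitesimal Thurston rigidity and the Fatou--Shishikura
inequality}, arXiv:math/9902158.

\bibitem[Gey]{Gey}
L.~Geyer, \emph{Brjuno optimality and small cycles for rational maps and
meromorphic functions of finite type}, arXiv:2612.29380.

\bibitem[Mas]{Mas}
D.~Masser, \emph{Rational values of the Riemann zeta function}, J. Number Theory
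\textbf{131} (2011), 2037--2046.

\bibitem[McQ]{McQ}
M.~McQuillan, \emph{Thurston vanishing}, arXiv preprint, November 2023.

\bibitem[Rit]{Ritt}
J.~F.~Ritt, \emph{Transcendental transcendency of certain functions of
Poincar\'e}, Math. Ann. \textbf{95} (1926), 671--682.

\bibitem[Shi]{Shi}
M.~Shishikura, \emph{On the quasiconformal surgery of rational functions}, Ann.
Sci. \'Ecole Norm. Sup. (4) \textbf{20} (1987), 1--29.

\bibitem[Tij]{Tij}
R.~Tijdeman, \emph{On the number of zeros of general exponential polynomials},
Indag. Math. \textbf{33} (1971), 1--7.

\bibitem[UU]{UU}
D.~Ulmer and G.~Urz\'ua, \emph{Bounding tangencies of sections on elliptic
surfaces}, Int. Math. Res. Not. (2021).

\bibitem[Wal]{Wal}
M.~Waldschmidt, \emph{Diophantine approximation on linear algebraic groups},
Grundlehren Math. Wiss. 326, Springer, 2000.

\bibitem[Yam]{Yam}
K.~Yamanoi, \emph{The second main theorem for small functions and related
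problems}, Acta Math. \textbf{192} (2004), 225--294.

\end{thebibliography}

\end{document}
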